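\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\fA}{\mathfrak A}
\newcommand{\bW}{\mathbf W}\newcommand{\bw}{\mathbf w}\newcommand{\bE}{\mathbf E}
\newcommand{\bp}{\bm\varphi}\newcommand{\eps}{\epsilon}\newcommand{\lee}{\preccurlyeq}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}

\title{Subconvexity for $\GL(n)$ $L$-functions of Steinberg level}
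\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$ and let $q$ be squarefree. Let $\sigma$ be a cuspidal representation of $\GL(n)$ over $\Q$ which is an unramified twist of the Steinberg representation at each prime dividing $q$, and is unramified at the other primes. We prove that
$$L\left(\tfrac12+it,\sigma\right)\ll q^{\frac{n-1}4-\delta},\qquad \delta=\delta(n)>0,$$
when $t$ and the archimedean parameters of $\sigma$ are bounded. The level may be prime, and neither self-duality nor the Ramanujan conjecture is assumed. It follows that every symmetric power $L$-function of a semistable elliptic curve, the symmetric cube for example, satisfies a subconvex bound in the conductor aspect. We also treat the convolution of $\sigma$ with a fixed tempered cusp form on $\GL(n-1)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sigma$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$, with analytic conductor $C(\sigma)$. The functional equation and the Phragm\'en--Lindel\"of principle give the convexity bound
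$$L(1/2,\sigma)\ll C(\sigma)^{1/4+\eps},$$
whereas the Riemann hypothesis would allow the exponent $\eps$. The subconvexity problem asks for any exponent below $1/4$. We solve it in the level aspect, in every rank $n\ge3$, for representations whose ramification is of Steinberg type. This is the ramification of the symmetric powers of newforms of squarefree level and trivial nebentypus.

For $n=1$ the level aspect is due to Burgess \cite{Bu}. For $n=2$ it goes back to Duke, Friedlander and Iwaniec \cite{DFI}, and Michel and Venkatesh \cite{MV} settled all aspects at once. On $\GL_3$, Li \cite{Li2} and Munshi \cite{Mu1,Mu2} treated the $t$-aspect and twists of a fixed form, and Blomer and Buttcane \cite{BB} treated generic spectral parameters. Nelson \cite{Ne2} proved subconvexity on $\GL_n$ when the archimedean parameters grow uniformly.

Much less is known in higher rank when the level varies. Munshi's preprint \cite{Mu3} concerns the symmetric square of a holomorphic newform of prime level. Mitra \cite{Mi} has recently bounded the symmetric squares of certain forms of level $p^2$. Kumar, Munshi and Singh \cite{KMS} handle $\GL_3\times\GL_2$ when both levels grow within a certain range. For unitary groups $U_{n+1}\times U_n$ with compact quotient, Marshall \cite{Ma} treated the depth aspect. Hu and Nelson \cite{HN} allowed the prime to vary, for representations of even depth. Their hypothesis excludes the Steinberg representation, and they pose the removal of the parity condition as a problem. For the families considered here with $n\ge4$, the best bounds known to us save only a power of a logarithm \cite{ST}.

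We say that $\sigma$ has \emph{Steinberg level} $q$ if $q$ is squarefree, $\sigma_p$ is an unramified twist of the Steinberg representation $\St_n$ for $p\mid q$, and $\sigma_p$ is unramified for $p\nmid q$. Its arithmetic conductor is then $q^{n-1}$.

\begin{theorem}\label{T1}
For every $n\ge3$ there is $\delta=\delta(n)>0$ with the following property. If $\sigma$ is a unitary cuspidal representation of $\GL_n$ over $\Q$ of Steinberg level $q$, then
$$L(1/2+it,\sigma)\ll q^{\frac{n-1}{4}-\delta}.$$
The implied constant depends only on $n$ and on a bound for $|t|$ and the archimedean parameters of $\sigma$.
\end{theorem}

This is the case $k=n-2$, $\pi=1$ of the next result.

\begin{theorem}\label{T2}
Let $n\ge3$, and let $k,d\ge1$ satisfy $k+1\mid n-1$ and $d\mid nk+1$. Fix a unitary cuspidal representation $\pi$ of $\GL_d$ over $\Q$ which is tempered at the finite places. Then, for $\sigma$ as in Theorem \ref{T1},
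$$L(1/2+it,\sigma\times\pi)\ll q^{\frac{d(n-1)}4-\delta},\qquad\delta=\delta(n)>0,$$
where the implied constant may also depend on $\pi$.
\end{theorem}

The value $k=n-2$ is always allowed. It covers every divisor $d$ of $(n-1)^2$, and in particular $\GL_n\times\GL_{n-1}$.

\begin{corollary}
Let $j\ge2$, and let $f$ be a holomorphic newform of weight $\kappa\ge2$, squarefree level $q$ and trivial nebentypus. Then, for some $\delta_j>0$,
$$L(1/2+it,\Sym^jf)\ll_{j,\kappa,t}q^{j/4-\delta_j}.$$
In particular this holds for all semistable elliptic curves over $\Q$ of conductor $q$.
\end{corollary}
\begin{proof}
The form $f$ has no complex multiplication. By Newton and Thorne \cite{NT}, $\Sym^jf$ is a cuspidal representation of $\GL_{j+1}$, compatible with the local correspondence at all places. It therefore has Steinberg level $q$, and its archimedean component depends only on $j$ and $\kappa$.
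\end{proof}

\begin{remark}
We have not computed $\delta$, nor the dependence on the archimedean parameters. The proof does not cover other kinds of ramification, such as representations of $\GL_3$ of prime conductor.
\end{remark}

We bound a Rankin--Selberg period on $\GL_{N+1}\times\GL_N$ by amplification \cite{DFI,IS} on the larger group, as in \cite{Ma,Ne1,Ne2,HN}. From Nelson \cite{Ne1,Ne2} we also take two further ideas: the centre of $\GL_N$ supplies the saving off the diagonal, and a Rankin--Selberg integral controls an Eisenstein wave packet in the cusp. The main new point is the choice of groups and test vectors. We place $k$ copies of $\sigma$ on $\GL_N$, $N=nk$, and construct vectors of level $p$ for which the trivial bound for the period is exactly the convexity bound. The construction needs $k+1\mid n-1$. For even $n$ a single copy of $\sigma$ therefore does not suffice; the symmetric cube, for instance, is bounded on $\GL_9\times\GL_8$.

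Section \ref{S2} collects standard facts. In Section \ref{S3} we construct the period and state the main estimate, whose proof is sketched in Section \ref{S4} and given in Sections \ref{S5} and \ref{S6}. The theorems are deduced in Section \ref{S7}.

\section{Review of automorphic forms}\label{S2}

\subsection{Notation}
Twisting $\sigma$, we may assume $t=0$. With the data of Theorem \ref{T2}, put
$$N=nk,\quad D=N+1,\quad m=\frac Dd,\quad b=\frac D{k+1},\quad c=k(n-1),\quad \vartheta=\frac cD,\quad \nu=\frac{cD}2 .$$
The number $b=n-(n-1)/(k+1)$ is an integer, and
\begin{equation}\label{num}
2\le b<n,\qquad k\le n-2,\qquad \vartheta=1-1/b .
\end{equation}
Fix a finite set $S_0$ of primes containing the ramified primes of $\pi$ and all primes up to a large constant $p_0(n)$. We replace $q$ by its largest divisor prime to $S_0$, and assume that $q$ is large. Let $S$ consist of $\infty$, $S_0$ and the primes dividing $q$. Products of bounded factors over $S$ are absorbed in $q^\eps$. We put $X=q^\eta$, where $\eta>0$ is chosen at the end. We write $A\lee B$ for $A\ll X^{O(1)}B$, \emph{with an exponent depending only on $n$}.

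In $\GL_r$, let $U_r$ be the upper unipotent subgroup, $K_r$ the standard maximal compact subgroup, and $P_r$ the stabilizer of the row $e_r=(0,\dots,0,1)$. The standard character $\psi$ of $\A/\Q$ defines a generic character of $U_r$. At finite places the integral points of these groups have volume one. We put $G=\GL_D$, embed $H=\GL_N$ as its upper left block, and write $[H]=H(\Q)\backslash H(\A)$. For a column $x$ and a row $y$, let
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar u(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}.$$
Let $Z\subset G$ be the torus of the elements $z(s)=\diag(1,\dots,1,s)$. For $\lambda\in i\R^k$ and $\mu\in i\R^m$ we consider the representations
$$\Sigma_\lambda=\Ind\big(\sigma|\cdot|^{\lambda_1}\otimes\dots\otimes\sigma|\cdot|^{\lambda_k}\big),\qquad
\Pi_\mu=\Ind\big(\tilde\pi|\cdot|^{-\mu_1}\otimes\dots\otimes\tilde\pi|\cdot|^{-\mu_m}\big)$$
of $H(\A)$ and $G(\A)$. Their local components are irreducible, unitary and generic. At $p\mid q$ both are tempered, $\Pi_{\mu,p}$ is unramified, and $\Sigma_{\lambda,p}$ has conductor $p^c$.

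\subsection{Whittaker models}
We identify a generic irreducible unitary representation $\tau$ of $\GL_r(\Q_v)$ with its Whittaker model. Restriction to $\GL_{r-1}$ is injective, and its image contains $C_c^\infty(U_{r-1}\backslash\GL_{r-1},\psi)$ \cite{BZ,Ja}. We use the inner product $\int_{U_{r-1}\backslash \GL_{r-1}}W_1\overline{W_2}$, which is invariant \cite{Ba,Be}. Invariance implies
\begin{equation}\label{RS1}
\int_{U_r\backslash\GL_r}W_1(g)\overline{W_2(g)}\,\Phi(e_rg)|\det g|\,dg=C_v\langle W_1,W_2\rangle\int_{\Q_v^r}\Phi,\qquad C_v\asymp1 .
\end{equation}
The spherical vector $W^\circ$ is normalized by $W^\circ(1)=1$. If $W$ is fixed by the principal congruence subgroup of level $p$, then $W(\diag(y_1,\dots,y_r)\kappa)=0$ for $\kappa\in K_r$ unless all $|y_i/y_{i+1}|\le p$.

We use the local functional equation of \cite{JPSS}. We also use the Whittaker--Plancherel theorem \cite{BP}. It expresses the squared norm of $F\in L^2(U_r\backslash\GL_r,\psi)$ as an integral, over tempered $\tau$, of $\sum_W|\int FW|^2$, where $W$ runs over an orthonormal basis of the $\psi^{-1}$-Whittaker model of $\tau$.

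The only parahoric subgroups with a fixed vector in $\St_r$ are the Iwahori subgroups. Mackey theory therefore gives the following fact.
\begin{itemize}
\item[(P)] If a representation induced from unramified twists of $\St_{r_1},\dots,\St_{r_j}$ has a nonzero vector fixed by a parahoric subgroup with at most $b$ blocks, then all $r_i\le b$.
\end{itemize}

\subsection{$L$-functions}
The local parameters of $\sigma$ at $p$ are bounded by $p^{1/2-1/(n^2+1)}$ \cite{LRS,MS}. By Li \cite{Li1}, the convexity bound holds for $L(s,\sigma\times\pi)$, and
\begin{equation}\label{up}
L^S(s,\sigma\times\tilde\sigma)\ll (q|s|)^\eps\big(1+|s-1|^{-1}\big)\qquad(\Re s\ge1).
\end{equation}

\begin{lemma}\label{low}
For real $t$ we have $L^S(1+it,\sigma\times\tilde\sigma)^{-1}\ll(q(1+|t|))^\eps$.
\end{lemma}
\begin{proof}
Humphries and Thorner \cite{HT} show that all zeros $\beta+i\gamma$ of $L(s,\sigma\times\tilde\sigma)$ satisfy $1-\beta\gg1/\log(q(2+|\gamma|))$, apart from at most one simple real zero $\beta_1<1$. The coefficients of $-L'/L$ are nonnegative. The usual partial fraction argument thus gives, for $1\le\Re s\le2$,
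$$\frac{L'}{L}(s,\sigma\times\tilde\sigma)=\frac1{s-\beta_1}-\frac1{s-1}+O(\log q|s|),$$
where the first term is omitted if $\beta_1$ does not exist. Integrating, we get $L(1+\eps+it)/L(1+it)\ll_\eps(q(1+|t|))^{O(\eps)}$. Finally $|L^S(1+\eps+it)|\ge L^S(1+\eps)^{-1}$ by positivity, and \eqref{up} applies.
\end{proof}

\subsection{Eisenstein series}
Our references are \cite{MW,Sh}. All vectors $f\in\Sigma_\lambda$ are taken to be spherical outside $S$. We norm them by inducing the above inner products on $\sigma_v$, $v\in S$. The Eisenstein series $E(f,\lambda)$ has Whittaker function
\begin{equation}\label{Wh}
\ell(\lambda)^{-1}\,W_{f,S}\otimes\bigotimes_{p\notin S}W_p^\circ,\qquad \ell(\lambda)=\prod_{i<j}L^S(1+\lambda_i-\lambda_j,\sigma\times\tilde\sigma).
\end{equation}
The Jacquet integral $f\mapsto W_{f,S}$ is an isometry \cite[Appendix A]{FLO}, up to a constant $q^{o(1)}$ that depends only on the measures and will be suppressed. The norm induced from the Petersson norm is a constant multiple of ours, and by \eqref{up} the constant is $O(q^\eps)$. The spectral theorem therefore gives
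\begin{equation}\label{Bes}
\Big\|\int E(f_\lambda,\lambda)\,d\lambda\Big\|^2\ll q^\eps\int\|f_\lambda\|^2d\lambda,\qquad
\int\sum_f|\langle\Xi,E(f,\lambda)\rangle|^2d\lambda\ll q^\eps\|\Xi\|^2 .
\end{equation}
Here $f$ runs over an orthonormal basis, and $\Xi\in L^2([H])$ has compact support. The same statements hold for fewer copies of $\sigma$, and for $\Pi_\mu$.

\section{Initial steps: Test vectors and the period}\label{S3}

At each $v\in S$ we shall choose $\bw_v\in C_c^\infty(U_N\backslash H,\psi)$ with values in a finite-dimensional Hilbert space $V_v$. Its component in $\Sigma_{\lambda,v}$ is
$$\bW'_{\lambda,v}=\sum_WW\otimes\int_{U_N\backslash H}\bw_v\overline W\ \in\ \Sigma_{\lambda,v}\otimes V_v,$$
where $W$ runs over an orthonormal basis. We view it as a $V_v$-valued Whittaker function, and put
$$B_v(\lambda)=\|\bW'_{\lambda,v}\|^2=\int_{U_N\backslash H}\langle\bW'_{\lambda,v},\bw_v\rangle .$$

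\subsection{The primes dividing $q$}
In this subsection all groups are over $\Q_p$, with $p\mid q$. Consider the order
$$\fA=\{g\in M_D(\Q_p):v_p(g_{ij})\ge(i-j)\vartheta\},$$
and let $\fA_r$ be its upper left $r\times r$ block. Put $\nu_i=\lceil(D-i)\vartheta\rceil$ and $\xi_i=\nu_i-(D-i)\vartheta$. By \eqref{num}, $\xi_i$ is the fractional part of $(D-i)/b$. Hence $\sum_i\nu_i=\nu$. Let $t_p=\diag(p^{-\nu_1},\dots,p^{-\nu_D})$, which lies in $H$. Then
$$J=t_p^{-1}\fA^\times t_p=\{\kappa\in K_D:\ p\mid\kappa_{ij}\text{ whenever }\xi_i>\xi_j\}$$
is a parahoric subgroup with $b$ blocks of size $k+1$. Let $\rho_p$ be the representation of $K_D$ on $V_p=L^2(K_D/J)$, with the probability measure. It factors through $\mathrm{PGL}_D(\F_p)$.

\begin{lemma}\label{supp}
Let $W$ be a right $J$-invariant Whittaker function on $G$. If $\|e_Dg\|=1$ and $W(g)\ne0$, then $|\det g|\le p^\nu$. Equality forces $g\in U_Dt_pJ$.
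\end{lemma}
\begin{proof}
We may take $g=\diag(p^{-a_i})w$, with $w$ a permutation matrix and $a_D=0$. The group $wJw^{-1}$ is defined like $J$, by a permutation $\xi'$ of $\xi$. Put $d_i=a_i-\xi_i'\in b^{-1}\Z$. The group $gJg^{-1}$ contains the elements of the root group $(i,i+1)$ of valuation at least $d_{i+1}-d_i$, and $\psi$ must be trivial on them. Thus $d_i-d_{i+1}<1$, and so $d_i-d_{i+1}\le\vartheta$. As $d_D\le0$, we get $d_i\le(D-i)\vartheta$. Summing gives $\sum a_i\le\nu$. Equality requires $d_i=(D-i)\vartheta$ for all $i$. Then $a_i=\nu_i$ and $\xi'=\xi$, so that $w\in J$.
\end{proof}

\begin{lemma}\label{Gvec}
Let $W^\natural\in\Pi_{\mu,p}$ be the average of $W^\circ$ over $\fA^\times$. Then $W^\natural(1)$ is independent of $\mu$, and
$$W^\natural(1)\asymp1,\qquad\|W^\natural\|^2\ll\vol(U_N\backslash U_N\fA_N^\times).$$
\end{lemma}
\begin{proof}
Let $g\in\fA^\times$ have Iwasawa component $\diag(y_i)$. If $W^\circ(g)\ne0$, then $|y_1|\le\dots\le|y_D|=\|e_Dg\|\le1$. Since $|\det g|=1$, all $|y_i|=1$. So the exterior product of the last $r$ rows of $g$ has norm one, for every $r$. All its coordinates other than the principal minor are divisible by $p$. Hence the lower right principal minors of $g$ are units. Conversely, if they are units, then $g$ is the product of an element of $U_D\cap\fA$ and a lower triangular element of $K_D$, and $W^\circ(g)=1$. So $W^\natural(1)$ is the proportion of such $g$. Choosing the diagonal entries one at a time shows that it is at least $(1-1/p)^D$.

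Let $\omega_0$ be Harish-Chandra's spherical function. As $\Pi_{\mu,p}$ is tempered, we have $\|W^\circ\|\ll1$. Averaging over the subgroup $U_D\cap\fA$ alone, we get
$$\|W^\natural\|^2\ll\vol(U_D\cap\fA)^{-1}\int_{U_D\cap\fA}\omega_0(u)\,du .$$
The domain meets $O(1)$ double cosets $\mathcal C=K_D\diag(p^{a_i})K_D$, all with $a_i\ll1$. The volume of $U_D\cap\mathcal C$ is one coefficient of the Satake transform of $1_{\mathcal C}$. These coefficients are nonnegative, with sum $\vol(\mathcal C)\omega_0(\mathcal C)$. Macdonald's formula gives $\vol(\mathcal C)\omega_0(\mathcal C)^2\ll1$, so the integral is $O(1)$. Finally $\lfloor(j+1)\vartheta\rfloor=\lceil j\vartheta\rceil$ by \eqref{num}, whence
$$\vol(U_D\cap\fA)^{-1}=\prod_{1\le i<j\le N}p^{-\lceil(j-i)\vartheta\rceil}\ll\vol(U_N\backslash U_N\fA_N^\times).\qedhere$$
\end{proof}

Define a $V_p$-valued Whittaker function on $G$ by
$$\bW_{\mu,p}(g)(\kappa)=C_p'\,W^\natural(g\kappa t_p^{-1})\qquad(\kappa\in K_D).$$
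Let $\bw_p$ be its restriction to $\{h\in H:|\det h|=p^\nu\}$, extended by zero to $H$. By the two lemmas, $\bw_p$ is independent of $\mu$ and is supported on $U_Nt_pK_N$. Moreover $\bw_p(\cdot)(\kappa)$ vanishes unless $\kappa\in(P_D\cap K_D)J$, a set of measure $\asymp1$. For such $\kappa$ its squared norm is $|C_p'W^\natural(1)|^2\vol(U_N\backslash U_N\fA_N^\times)$. We choose $C_p'>0$ so that $\|\bw_p\|=1$ in $L^2(U_N\backslash H)$. Then $\|\bW_{\mu,p}\|\ll1$.

\begin{lemma}\label{Hvec}
We have $B_p(\lambda)\asymp p^{-\nu}$.
\end{lemma}
\begin{proof}
The lattice $\mathfrak L=\bigoplus_{i\le N}p^{\nu_i}\Z_p$ of rows is stable under $\fA_N$, and has volume $p^{-\nu}$. The group
$$J'=\{h\in\fA_N^\times:e_Nh\in e_N+\mathfrak L\}$$
acts transitively on $e_N+\mathfrak L$. Let $w_1$ and $w'$ be the $\psi$-equivariant functions supported on $U_N\fA_N^\times$ and $U_NJ'$, and equal to $1$ on $\fA_N^\times$ and $J'$ respectively. For $x\in\Z_p^N$, the function $\bw_p(ht_p)(u(x))$ is a constant multiple of $\psi(e_Nht_px)w_1(h)$. Also $P_D\cap K_D=K_Nu(\Z_p^N)$. In the mean square over $x$, orthogonality separates the classes of $e_Nh$ modulo $\mathfrak L$. This splits $w_1$ into disjoint right translates of $w'$. Therefore
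$$B_p(\lambda)=\|w'\|^{-2}\sum_W\Big|\int w'\overline W\Big|^2=\vol(U_N\backslash U_NJ')\sum_{W\in\Sigma_{\lambda,p}^{J'}}|W(1)|^2,$$
with both sums over orthonormal bases.

Let $W_0\in\Sigma_{\lambda,p}$ be the vector whose restriction to $\GL_{N-1}$ is supported on $U_{N-1}\fA_{N-1}^\times$ and equals $1$ on $\fA_{N-1}^\times$. It is fixed by $J'\cap P_N$. We have $\langle W,W_0\rangle=W(1)\|W_0\|^2$ for $J'$-fixed $W$, and $\vol(U_N\backslash U_NJ')\asymp p^{-\nu}\|W_0\|^2$. Thus
$$B_p(\lambda)\asymp p^{-\nu}\|W_0^{J'}\|^2/\|W_0\|^2,$$
where $W_0^{J'}$ is the average of $W_0$ over $J'$. Since $p>p_0$, it suffices to show that each element of $J'$ moves $W_0$ by $O(p^{-1/2}\|W_0\|)$. The central character is unramified, so the diagonal units fix $W_0$. It remains to treat $\bar u(y)\in\GL_N$ with $v_p(y_i)\ge\nu_i$ for $i<N$.

For $W\in\Sigma_{\lambda,p}$ and $h\in\GL_{N-1}$, put $F_W(h)=W\left(\begin{smallmatrix}0&1\\h&0\end{smallmatrix}\right)$. If $\tau$ is a tempered representation of $\GL_{N-1}$ with central character $\omega_\tau$, the functional equation reads
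$$\int F_WW_\tau=\omega_\tau(-1)^{N-1}\gamma(\tfrac12,\Sigma_{\lambda,p}\times\tau,\psi)\int WW_\tau .$$
The factor has modulus one, so $\|F_W\|=\|W\|$. For $W=W_0$, only those $\tau$ with an $\fA_{N-1}^\times$-fixed vector contribute. By (P) they are induced from unramified twists of representations $\St_r$ with $r\le b<n$. The parameter of $\St_n\times\St_r$ is the sum of those of $\St_{n+r-1-2j}$ for $0\le j<r$. Its twist by an unramified character $\omega$ thus has root number $(-\omega(p))^{r(n-1)}$. The $L$-factors at $1/2$ are $1+O(p^{-1/2})$. Hence
$$\gamma(\tfrac12,\Sigma_{\lambda,p}\times\tau,\psi)=\varepsilon_0\,\omega_\tau(p^c)\big(1+O(p^{-1/2})\big),$$
where $|\varepsilon_0|=1$ and $\varepsilon_0$ is independent of $\tau$. By the Plancherel theorem, $F_{W_0}(h)$ differs from $\varepsilon_0W_0(\diag(p^{-c}h,1))$ by a function of norm $O(p^{-1/2}\|W_0\|)$.

Translating $W$ by $\bar u(y)$ multiplies $F_W(h)$ by $\psi((yh^{-1})_1)$. For $h\in p^cU_{N-1}\fA_{N-1}^\times$, the $i$th term of $(yh^{-1})_1$ has valuation at least $(D-i)\vartheta+(i-1)\vartheta-c=-\vartheta>-1$. So the multiplier is $1$ on this set, and the claim follows.
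\end{proof}

\begin{lemma}\label{zeta}
For $\Re z$ large,
$$\int_{U_N\backslash H}\langle\bW'_{\lambda,p},\bW_{\mu,p}\rangle\,|\det|^z=p^{\nu z}B_p(\lambda)\,L(\tfrac12+z,\Sigma_{\lambda,p}\times\tilde\Pi_{\mu,p}).$$
\end{lemma}
\begin{proof}
The integral divided by the $L$-factor is a Laurent polynomial in $p^z$. By Lemma \ref{supp} its exponents are at most $\nu$, and the coefficient of $p^{\nu z}$ is $B_p(\lambda)$. The transpose of $J$ is conjugate to $J$ in $K_D$, so Lemma \ref{supp} also applies to the dual integral in the functional equation. The exponents of the dual polynomial are therefore at least $-\nu$. The $\varepsilon$-factor is a constant multiple of $p^{-cDz}=p^{-2\nu z}$. Hence the exponents of the original polynomial are at least $\nu$.
\end{proof}

\subsection{The other places of $S$}
Here $V_v=\mathbb C$. Let $\bW_{\mu,v}\in\Pi_{\mu,v}$ be the vector whose restriction to $H$ is $\bw_v$.

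\begin{lemma}\label{aux}
For $v\in S_0\cup\{\infty\}$ one can choose $\bw_v$, independently of $\sigma$ and $q$, so that $B_v(\lambda)\gg1$ for $|\lambda|\le1$, and so that the following holds for all $\lambda$ and for $|\mu|\le1$.

For $v\in S_0$, the vectors $\bW_{\mu,v}$ and $\bW'_{\lambda,v}$ have norm $O(1)$ and are invariant under fixed open subgroups. For $v=\infty$, each Sobolev norm of $\bW_{\mu,v}$ is $O(1)$, and each Sobolev norm of $\bW'_{\lambda,v}$ is $O_j((1+|\lambda|)^{-j})$ for every $j$.
\end{lemma}
\begin{proof}
For fixed $\bw_v$, the Cauchy--Schwarz inequality and \eqref{RS1} give $\int\bw_v\overline W\ll\|W\|$. So $\|\bW'_{\lambda,v}\|\ll1$. The map $\bw_v\mapsto\bW'_{\lambda,v}$ is equivariant, and the Casimir eigenvalue of $\Sigma_{\lambda,\infty}$ has size $|\lambda|^2$ for large $\lambda$. This gives the upper bounds and the invariance for $\bW'_{\lambda,v}$.

For $v\in S_0$ we use Howe vectors \cite[\S5]{Ch}. Let $\bar B_r$ be the group of lower triangular $g\in\GL_r$ with $v_p((g-1)_{ij})\ge e(2i-2j+1)$ for $i\ge j$, where $e$ is large and fixed. Every generic representation of $\GL_r$ of bounded conductor contains a Whittaker function that equals $1$ on $\bar B_r$, is invariant under a fixed open subgroup, and is supported on $U_{r-1}\bar B_{r-1}$ when restricted to $\GL_{r-1}$. Let $\bw_v$ be this restriction for $r=D$. Testing it against the Howe vector of $\Sigma_{\lambda,v}$ gives $B_v(\lambda)\gg1$.

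At $\infty$, the Lie algebra acts on restrictions to $\GL_{r-1}$ by differential operators whose coefficients are polynomial in the infinitesimal character (see \cite{Ja,Ne2}). Indeed, modulo the right ideal generated by the elements $Y-d\psi(Y)$, $Y\in\mathrm{Lie}(U_r)$, the enveloping algebra is spanned by products of its centre with $\mathcal U(\mathfrak{gl}_{r-1})$. On the graded algebra for the Kazhdan filtration, this says that a Hessenberg matrix with ones on the subdiagonal is a polynomial function of its upper left block and its characteristic polynomial.

So a vector with a given compactly supported restriction has bounded Sobolev norms when the infinitesimal character is bounded. This applies to $\bW_{\mu,\infty}$. For $|\lambda|\le1$ it also provides $W\in\Sigma_{\lambda,\infty}$ with $W(1)=1$ and bounded Sobolev norms. Then $\Re W\ge1/2$ on a fixed neighbourhood of $1$. Take $\bw_\infty(h)=\int_{U_N}\psi(u)^{-1}\phi(uh)\,du$, where $\phi\ge0$ is a fixed bump function supported in this neighbourhood.
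\end{proof}

\subsection{The period}
Put $V=\bigotimes_{p\mid q}V_p$, $\rho=\bigotimes\rho_p$ and $B=\prod_{v\in S}B_v$. For $p\notin S$ let $\bW_{\mu,p}$ and $\bW'_{\lambda,p}$ be the normalized spherical vectors, and let $\bw_p$ be supported on $U_NK_N$ and equal to $1$ on $K_N$. We drop the index $v$ for products over all places.

For $\mu$ with distinct coordinates, let $\bE_\mu$ be the $V$-valued Eisenstein series attached to $\Pi_\mu$ with Whittaker function $\bW_\mu$. The vector $\bW_{\mu,2}$ lies in the $P_D$-submodule $C_c^\infty(U_D\backslash P_D,\psi)$, all of whose Jacquet modules vanish \cite{BZ}. So the constant terms of $\bE_\mu$ vanish on $P_D(\A)$, and
\begin{equation}\label{Four}
\bE_\mu(g)=\sum_{\gamma\in U_N(\Q)\backslash H(\Q)}\bW_\mu(\gamma g)\qquad(g\in P_D(\A)).
\end{equation}

On $H$ we start from the compactly supported Poincar\'e series
$$\mathcal P(h)=\sum_{\gamma\in U_N(\Q)\backslash H(\Q)}\bw(\gamma h),\qquad\text{and put}\qquad
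\mathbf f_\lambda=\sum_ff\otimes\int_{[H]}\mathcal P\,\overline{E(f,\lambda)}\ \in\Sigma_\lambda\otimes V,$$
with $f$ running over an orthonormal basis. By \eqref{Wh}, we have $\|\mathbf f_\lambda\|^2=|\ell(\lambda)|^{-2}B(\lambda)$, and $E(\mathbf f_\lambda,\lambda)$ has Whittaker function $|\ell(\lambda)|^{-2}\bW'_\lambda$. By the functional equation and unitarity, the intertwining operator attached to a permutation $w$ sends $\mathbf f_\lambda$ to $\mathbf f_{w\lambda}$.

Let $\chi$ be a symmetric function on $i\R^k$, with $\chi\ll q^\eps$, whose Fourier transform is smooth and supported in a ball of radius $O(\log X)$. Let $z_0\in H(\R)$ be the positive scalar matrix of determinant $q^\nu$. Define the wave packet
$$\bp(h)=q^{\nu/2}\int_{i\R^k}\chi(\lambda)E(\mathbf f_\lambda,\lambda)(hz_0)\,d\lambda .$$
Lemmas \ref{low}, \ref{Hvec}, \ref{aux} and \eqref{Bes} give $\|\bp\|\ll q^\eps$. At $p\mid q$ we have
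\begin{equation}\label{equi}
\bE_\mu(g\kappa)=\rho(\kappa)^{-1}\bE_\mu(g)\quad(\kappa\in K_D),\qquad \bp(h\kappa)=\rho(\kappa)^{-1}\bp(h)\quad(\kappa\in K_N).
\end{equation}
The centre of $K_N$ acts trivially on $\Sigma_{\lambda,p}$, and that of $K_D$ acts trivially on $V_p$. Hence
\begin{equation}\label{Zfix}
\bp(h)\text{ is fixed by }\rho_p(Z(\F_p))\text{ for all }p\mid q .
\end{equation}
Our period is
$$I(\mu)=\int_{[H]}\langle\bp(h),\bE_\mu(h)\rangle\,dh .$$
Lemma \ref{const} will show that $|\det h|$ is bounded above and below on the support of $\bp$. On that range $\bW_\mu$ has compact support modulo $U_N(\A)$, so the integral converges.

\begin{proposition}\label{main}
There is $\delta_0=\delta_0(n)>0$ such that, if $\eta$ is small, then $I(\mu)\lee q^{-\delta_0}$ for some $\mu$ with distinct coordinates and all $|\mu_j|\le1/X$.
\end{proposition}

\section{Outline of proof}\label{S4}

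This section is only a guide. Suppose that $q=p$ is prime and $\pi=1$. By Lemmas \ref{Hvec} and \ref{zeta}, the period behaves like
$$\big(p^{-(n-1)/4}L(1/2,\sigma)\big)^{kD}.$$
Both $\bp$ and $\bE_\mu$ have norm about one. So convexity corresponds to $I(\mu)\ll1$, and any power saving is enough.

We amplify $\bE_\mu$ and then remove it by Bessel's inequality. What remains is a sum of correlations $\langle\rho(\gamma)\bp(h_2),\bp(h_1)\rangle$ over rational matrices $\gamma$ of small height. The block diagonal $\gamma$ give Hecke operators on $H$, and there the amplifier saves a power of its length. For the other $\gamma$, the two vectors are fixed by different conjugates of the torus $Z(\F_p)$. We show that they are nearly orthogonal, unless $\bp(h_2)$ has a large component fixed by the unipotent element attached to some short vector.

A Rankin--Selberg integral shows that such components have mass about $1/p$. The same integral lets us discard the cusp of $[H]$. When $k>1$ it has degenerate terms, which come from the constant terms of $\bp$. These are small because $\bp$ is cut out of a Poincar\'e series, whose constant terms live far from the cusp.

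\section{The mass of the wave packet}\label{S5}

For $1\le r\le N$ let $Q_r\subset H$ be the standard parabolic subgroup of type $(N-r,r)$. We write $h=u\diag(g_1,g_2)\kappa$, with $g_2\in\GL_r(\A)$, for the corresponding Iwasawa decomposition. Put
$$\mathfrak h_r=q^{\vartheta r(N-r)(N-2)/(2N)} .$$

\begin{lemma}\label{const}
On the support of $\bp$ we have $|\det h|^{\pm1}\lee1$. On the support of its constant term along $Q_r$ we have $\mathfrak h_r\lee|\det g_2|$.
\end{lemma}
\begin{proof}
The function $\bw$ is supported on $U_N(\A)\,t\,\mathcal K$, where $t=(t_p)_{p\mid q}$ and $\mathcal K$ is a fixed compact set. Thus $|\det h|\asymp q^\nu$ on the support of $\mathcal P$.

Sort the terms of $\mathcal P$ by the double cosets $U_NwQ_r$, where the permutation $w$ sends the last $r$ indices to a set $\mathcal I$. In the constant term, $\psi$ is integrated over the root groups $(i,j)$ with $i<j$, $i\notin\mathcal I$, $j\in\mathcal I$. The result is zero unless none of these roots is simple, that is, unless $\mathcal I=\{1,\dots,r\}$. In that case, for $\gamma\in wQ_r(\Q)$, the product formula shows that $|\det g_2|$ is the adelic norm of the exterior product of the first $r$ rows of $\gamma h$. The leading minors of an element of $U_N$ equal $1$. So $\gamma h\in U_N(\A)t\mathcal K$ implies
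\begin{equation}\label{ht}
|\det g_2|\gg q^{\nu_1+\dots+\nu_r}.
\end{equation}

Now let $\theta_\xi$ be a pseudo-Eisenstein series with cuspidal datum $\sigma^{\otimes k}$. The residual Eisenstein series with this datum are not generic \cite{MW2}, so $\mathcal P$ is orthogonal to them. Since $\chi$ is symmetric, the spectral theorem shows that the pairing of $\int\chi(\lambda)E(\mathbf f_\lambda,\lambda)d\lambda$ with $\theta_\xi$ is a constant multiple of the pairing of $\mathcal P$ with $\theta_{\xi'}$. Here the Mellin transform of $\xi'$ is $\bar\chi$ times that of $\xi$. Thus $\xi'$ is a convolution of $\xi$, which moves each of the $k$ determinants by a factor at most $X^{O(1)}$.

The pairing therefore vanishes if $\xi$ is supported where \eqref{ht} fails by a large power of $X$. An automorphic function on a Levi subgroup is determined by its cuspidal components. So \eqref{ht}, and likewise $|\det h|\asymp q^\nu$, hold up to factors $X^{O(1)}$ for $\int\chi(\lambda)E(\mathbf f_\lambda,\lambda)d\lambda$. It remains to translate by $z_0$ and to note that
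$$\sum_{i\le r}\nu_i-\frac{r\nu}N=\frac1N\sum_{i\le r<j\le N}(\nu_i-\nu_j)\ge\frac\vartheta N\sum_{i\le r<j\le N}(j-i-1)=\frac{\vartheta r(N-r)(N-2)}{2N}.\qedhere$$
\end{proof}

For $h\in H(\A)$ and $R>0$, let $Y_R(h)$ be the set of nonzero rows $y\in\Q^N$ such that $yh$ is integral at the finite places and has length at most $R$ at $\infty$. Define the set $Y^*_R(h)$ of columns $x$ in the same way, using $h^{-1}x$. For a $p$-integral row $y$, let $\Theta_{p,y}$ be the orthogonal projection of $V_p$ onto the vectors fixed by $\bar u(y)$. For a column $x$, define $\Theta_{p,x}$ using $u(x)$. For $q'\mid q$, let $\Theta_{q',\cdot}$ be the product of these projections over $p\mid q'$.

\begin{lemma}\label{mass}
For $q'\mid q$ and $0<R\le q$,
$$\int_{[H]}\sum_{y\in Y_R(h)}\|\Theta_{q',yh}\bp(h)\|^2dh+\int_{[H]}\sum_{x\in Y_R^*(h)}\|\Theta_{q',h^{-1}x}\bp(h)\|^2dh\lee\frac{R^N}{q'} .$$
\end{lemma}
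\begin{proof}
Let $\Phi$ be the indicator function of the adelic rows that are integral at the finite places and have length at most $R$ at $\infty$. Unfold the first integral to $P_N(\Q)\backslash H(\A)$. Then apply Parseval's identity along the columns of $U_N$, one after another. We obtain $\sum_{r=1}^NM_r$, where
$$M_r=\int_{K_N}\int_{[\GL_{N-r}]}\int_{U_r(\A)\backslash\GL_r(\A)}\|\Theta_{q',e_Nh}\bp_r(h)\|^2\,\Phi(e_Nh)\,\delta_{Q_r}^{-1}(h)\,dg_2\,dg_1\,d\kappa .$$
Here $h=\diag(g_1,g_2)\kappa$, and $\bp_r$ is the Whittaker coefficient in $g_2$ of the constant term of $\bp$ along $Q_r$. It vanishes unless $r=jn$ for an integer $j$. We claim that for fixed $s>1$,
\begin{equation}\label{Mr}
M_r\lee\mathfrak h_r^{-s}R^{rs}q^{(s-1)r(r-1)/2}.
\end{equation}

Drop the projection. By Lemma \ref{const} we may insert the factor $(X^{O(1)}|\det g_2|/\mathfrak h_r)^s$. Since $\chi$ is symmetric and the intertwining operators permute the $\mathbf f_\lambda$, all Weyl terms in the constant term contribute equally. The constant term is thus a bounded multiple of the wave packet formed from the same data on the Levi subgroup. Write $\lambda=(\lambda',\lambda'')$ according to its two blocks. We apply \eqref{Bes} in $g_1$, \eqref{Wh} in $g_2$, and the Cauchy--Schwarz inequality in $\lambda''$. Lemma \ref{low} bounds the factors $\ell(\lambda)^{-1}$ and $\ell(\lambda'')^{-1}$. The places outside $S$ give at most $L^S(s,\sigma\times\tilde\sigma)^{j^2}\ll q^\eps$. Hence
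$$M_r\lee\frac{q^\nu}{\mathfrak h_r^{s}}\int(1+|\lambda|)^{O(1)}\prod_{v\in S}\int_{K_N}\int_{U_r\backslash\GL_r}\|\mathbf f_v(\kappa)(g_2)\|^2\,\Phi_v(0,e_rg_2)|\det g_2|^s\,dg_2\,d\kappa\,d\lambda .$$
Here $\mathbf f_v$ is the vector $\bW'_{\lambda,v}$ in the model induced from $Q_r$, with the second factor in its Whittaker model.

Write $g_2=z\diag(g,1)\kappa'$ with $z$ scalar. The integral over $z$ is $O(R^{rs})$ at $\infty$ and $O(1)$ elsewhere. What remains is the integral defining $\|\mathbf f_v\|^2$, with the extra weight $|\det g|^{s-1}$. At $p\mid q$ the vector has level $p$, so $|\det g|\le p^{r(r-1)/2}$ on its support. At $S_0$ the weight is bounded for the same reason. At $\infty$, a simple root vector acts on the torus as multiplication by its root, so the weight is absorbed by a Sobolev norm. Lemmas \ref{Hvec} and \ref{aux} now give \eqref{Mr}.

Let $r<N$, so that $r\le N-n$. Take $s=N/r$. The exponent of $q$ in \eqref{Mr} is $-\frac12(N-r)\big(\vartheta(N-2)-r+1\big)$. By \eqref{num},
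$$\vartheta(N-2)=N-k-3+3/b\ \ge\ r-1+3/b .$$
The exponent is thus at most $-3n/(2b)<-1$, and $M_r\lee R^N/q$.

For $r=N$ take $s=1+\eps$, and keep the projection. By \eqref{RS1}, the local integral at $p\mid q'$ is
$$\ll p^{O(\eps)}\int_{\Z_p^N}\|(1\otimes\Theta_{p,y})\bW'_{\lambda,p}\|^2\,dy .$$
Decompose $V_p$ under the abelian group $\bar u(\F_p^N)$. On the eigenspace of a nontrivial character, $\Theta_{p,y}$ has average $1/p$. The trivial eigenspace, as a representation of $K_N$, is a sum of spaces $L^2(K_N/J_0)$, where $J_0$ is parahoric with $b-1$ blocks of size $k+1$ and one of size $k$. By (P) and $b<n$, no such $J_0$ fixes a nonzero vector of $\Sigma_{\lambda,p}$. Since $\bW'_{\lambda,p}$ is a $K_N$-invariant element of $\Sigma_{\lambda,p}\otimes V_p$, it has no component in the trivial eigenspace. So the last integral equals $B_p(\lambda)/p$, and $M_N\lee R^N/q'$.

For the second integral of the lemma, apply the same argument to $\bp({}^th^{-1})$. This is a wave packet attached to $\tilde\sigma$ with the same norms. It satisfies Lemma \ref{const} because $\mathfrak h_r=\mathfrak h_{N-r}$. The vectors of $V_p$ fixed by $u(\F_p^N)$ have the same description as above.
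\end{proof}

For $A\ge1$, put $\bp_A(h)=\bp(h)$ if $Y_{1/A}(h)$ is empty, and $\bp_A(h)=0$ otherwise. Let $I_A(\mu)$ be the period with $\bp_A$ in place of $\bp$. Lemma \ref{mass} gives
\begin{equation}\label{tail}
\|\bp-\bp_A\|^2\lee A^{-N}.
\end{equation}

\begin{lemma}\label{cusp}
For $|\mu|\le1$ we have $I(\mu)-I_A(\mu)\lee A^{-1/2}$.
\end{lemma}
\begin{proof}
Write \eqref{Four} as $\bE_\mu(h)=\sum_y\bE_y(h)$, grouping the terms by $y=e_N\gamma$. If $\bE_y(h)\ne0$, then $yh$ is bounded at $\infty$ and at $S_0$, and integral outside $S$. At $p\mid q$, the vector $\bE_y(h)$ is an eigenvector of $\rho_p(u(\Z_p^N))$, and its character determines $yh_p$ modulo $\Z_p^N$. So $\bE_y(h)$ and $\bE_{y'}(h)$ are orthogonal unless $y=y'$ or a fixed multiple of $y-y'$ lies in $Y_{R_0}(h)$, where $R_0\ll1$. Therefore
$$\|\bE_\mu(h)\|^2\le\mathcal N(h)\sum_y\|\bE_y(h)\|^2,\qquad\mathcal N(h)=1+\#Y_{R_0}(h).$$
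By Parseval's identity, the integral of $\sum_y\|\bE_y\|^2$ over the range $|\det h|^{\pm1}\lee1$ is
$$\lee\int_{U_N(\A)\backslash H(\A)}\|\bW_\mu\|^2|\det|^\eps\lee L^S(1+\eps,\Pi_\mu\times\tilde\Pi_\mu)\lee1 .$$
At $p\mid q$ we used Lemma \ref{supp} and $\|\bW_{\mu,p}\|\ll1$.

In this range the lattice defined by $h$ has covolume at least $X^{-O(1)}$. If its shortest vector has length about $R\le1$, Minkowski's second theorem gives $\mathcal N(h)\lee R^{1-N}$. Summing Lemma \ref{mass} over dyadic $R\le1/A$, we get $\int\mathcal N\|\bp-\bp_A\|^2\lee1/A$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{The amplified correlation problem}\label{S6}

The cancellation off the diagonal comes from the following lemma. Let $\Theta_Z$ denote the projection onto the vectors fixed by $Z(\F_p)$.

\begin{lemma}\label{fin}
Let $x\ne0$ be a column and $y$ a row over $\F_p$, with $1+yx\ne0$. Let $F$ be a vector in a unitary representation of $G(\F_p)$. Suppose that $F$ is fixed by $Z(\F_p)$ and is orthogonal to the vectors fixed by $u(x)$. Then
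$$\|\Theta_Z\,\bar u(y)u(x)F\|\ll p^{-1/4}\|F\| .$$
The same holds with the roles of rows and columns exchanged.
\end{lemma}
\begin{proof}
The last assertion follows by applying the inverse transpose. Put $\beta=yx$. The matrices $\zeta(r)=\diag(1+rxy,1+r\beta)$, with $1+r\beta\ne0$, form an abelian group commuting with $Z$, $u(x)$ and $\bar u(y)$. So we may assume that $F$ is a unit eigenvector of this group.

Conjugation by $z(s)$ sends $u(x)$ to $u(x/s)$ and $\bar u(y)$ to $\bar u(sy)$. Hence $\langle u(rx)F,F\rangle$ is constant for $r\ne0$. Its sum over all $r$ is zero, so the constant is $-1/(p-1)$. The Gram matrix of the vectors $u(rx)F$ therefore has norm at most $2$. It follows that
\begin{equation}\label{M2}
\sum_{r\in\F_p}|M(r)|^2\le2,\qquad M(r)=\langle\bar u(y)u(rx)F,F\rangle .
\end{equation}

With $g=\bar u(y)u(x)$, the quantity $\|\Theta_ZgF\|^2$ is the average over $s\in\F_p^\times$ of $\langle g_sF,F\rangle$, where
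$$g_s=g^{-1}z(s)gz(s)^{-1}=u(-x)\,\bar u((s-1)y)\,u(x/s).$$
Put $\Delta=1-(s-1)\beta$. For all but at most two values of $s$ we have $s\ne1$ and $\Delta\ne0$. Multiplying out, we then find
$$g_s=\zeta(1-s)\,\bar u\Big(\frac{s-1}{\Delta}\,y\Big)\,z(\Delta^{-2})\,u\Big(\Big(\frac1s-\frac1\Delta\Big)x\Big).$$
Since $F$ is fixed by $Z$, this gives
$$|\langle g_sF,F\rangle|=\big|M\big(-(1+\beta)(s-1)^2/s\big)\big| .$$
As $1+\beta\neq0$, the argument takes each value at most twice. By \eqref{M2}, the average over $s$ is $O(p^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $A$ and $L$ be small powers of $q$, and let $\mathcal L$ be the set of primes $l\in[L,2L]$ outside $S$. Let $T_l$ be $l^{-N/2}$ times the indicator function of $K_D\diag(l,1,\dots,1)K_D$. If $a_\pi(l)\ll1$ is the $l$th Dirichlet coefficient of $L(s,\pi)$, then the amplifier $|\mathcal L|^{-1}\sum_{l\in\mathcal L}a_\pi(l)T_l$ acts on $\bE_\mu$ by
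$$|\mathcal L|^{-1}\sum_{l\in\mathcal L}|a_\pi(l)|^2\sum_jl^{\mu_j}.$$
For $|\mu_j|\le1/X$ this has modulus $\gg1$, by the prime number theorem for $\pi\times\tilde\pi$.

We extend the amplifier to an $\mathrm{End}(V)$-valued function $f$ on $G(\A)$. At $p\mid q$ we take $\rho_p1_{K_D}$, which fixes $\bE_\mu$ by \eqref{equi}. At $S_0$ we take the normalized indicator function of a small open subgroup. At $\infty$, a parametrix for a high power $\mathcal D$ of an elliptic element of the enveloping algebra gives
$$\bW_{\mu,\infty}=\Pi_{\mu,\infty}(f_1)\mathcal D\bW_{\mu,\infty}+\Pi_{\mu,\infty}(f_2)\bW_{\mu,\infty}.$$
Here $f_1,f_2$ are fixed continuous functions supported in a small neighbourhood of $1$. We take $f_\infty$ to be either of them, and put
$$\Xi(g)=\int_{[H]}\sum_{\gamma\in G(\Q)}f(h^{-1}\gamma g)^*\,\bp_A(h)\,dh .$$
Then $I_A(\mu)$ is bounded by a sum of two pairings on $[G]$, of such a $\Xi$ with $\mathcal D\bE_\mu$ or $\bE_\mu$.

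Consider the set where $|\mu_j|\le1/X$ and $|\mu_i-\mu_j|\ge X^{-2}$ for $i\ne j$. It has measure $\gg X^{-m}$. On it, $\mathcal D\bE_\mu$ and $\bE_\mu$ are Eisenstein series of vectors of norm $\lee1$, by \eqref{Wh} and Lemmas \ref{Gvec} and \ref{aux}. So \eqref{Bes} provides a $\mu$ in this set with $I_A(\mu)\lee\|\Xi\|$, for one of the two choices of $\Xi$. With $F(g)=\int f(gg')f(g')^*dg'$ we have
\begin{equation}\label{geo}
\|\Xi\|^2=\int_{[H]}\int_{[H]}\sum_{\gamma\in G(\Q)}\big\langle F(h_1^{-1}\gamma h_2)\bp_A(h_2),\bp_A(h_1)\big\rangle\,dh_1\,dh_2 .
\end{equation}
The function $F$ is an average, with bounded coefficients, of terms indexed by $(l_1,l_2)\in\mathcal L^2$. Its component at $p\mid q$ is $\rho_p1_{K_D}$. Write $\gamma=\left(\begin{smallmatrix}\alpha&x\\y&s\end{smallmatrix}\right)$, with $\alpha$ of size $N\times N$.

\emph{The diagonal terms $x=0$, $y=0$.} For each pair $(l_1,l_2)$ there are $O(1)$ possible values of $s$. For each of them, the sum over $\alpha$ unfolds to $\langle\mathcal T\bp_A,\bp_A\rangle$, where $\mathcal T$ is convolution on $H(\A)$ with the corresponding term of $h\mapsto F(\diag(h,s))$. Trivially $\|\mathcal T\|\ll L^{O(1)}$. By \eqref{tail}, replacing $\bp_A$ with $\bp$ costs $\lee L^{O(1)}A^{-N/2}$. The components of $\mathcal T$ away from $l_1l_2$ have total norm $O(1)$.

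The function $h\mapsto T_l(\diag(h,s))$ is $l^{-1/2}$ times the normalized Hecke operator of $H$ if $v_l(s)=0$. It is $l^{-N/2}1_{K_N}$ if $v_l(s)=1$, and zero otherwise. So it acts on the spherical vector of each $\Sigma_{\lambda,l}$ by $O(l^{-1/(n^2+1)})$, and so does its adjoint. This handles $l_1\ne l_2$.

For $l_1=l_2=l$, the function $T_l*T_l^*$ is $l^{-N}$ times the indicator function of the double coset of $\diag(l,1,\dots,1,l^{-1})$, plus $O(1)1_{K_D}$. On $H$, the first term becomes $l^{-N}$ times the indicator function of the double coset of $\diag(l,1,\dots,1,l^{-1})$ or of $\diag(l^{\pm1},1,\dots,1)$. These indicator functions have eigenvalues $O(l^N)$ on $\Sigma_{\lambda,l}$. So each pair $l_1=l_2$ contributes $O(\|\bp\|^2)$. Altogether the diagonal terms are
\begin{equation}\label{dg}
\lee L^{-2/(n^2+1)}+L^{O(1)}A^{-N/2}.
\end{equation}

\emph{The remaining terms.} Take $h_1,h_2$ in a fundamental domain contained in the product of a Siegel set of $H(\R)$ with $H(\widehat\Z)$. On the support of $\bp_A$, which has volume $\lee1$, the real components of $h_i^{\pm1}$ have entries $\lee A^{O(1)}$. By \eqref{equi} we may take the components at $p\mid q$ to be trivial.

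A matrix $\gamma$ that contributes to \eqref{geo} lies in $K_D$ at all $p\mid q$. The numerators and denominators of its entries are $\lee(AL)^{O(1)}$, and hence so is the number of such $\gamma$. Its term is $\ll L^{O(1)}|\langle\rho(\gamma)\bp(h_2),\bp(h_1)\rangle|$. Since $h_1^{-1}\gamma h_2$ is close to $1$ at $\infty$, we have $s\ne0$ and $\det\alpha\ne0$.

Suppose that $x\ne0$. With $s'=\det\gamma/\det\alpha$,
$$\gamma=\diag(\alpha,s')\,\bar u(y/s')\,u(\alpha^{-1}x),\qquad 1+(y/s')\alpha^{-1}x=s/s' .$$
Let $x_0$ be a primitive integral column proportional to $\alpha^{-1}x$. Let $q_\gamma$ be the product of the primes $p\mid q$ at which $s$ and $\det\alpha$ are units and $x\not\equiv0$. Then $q/q_\gamma\lee(AL)^{O(1)}$. For $p\mid q_\gamma$ the projections $\Theta_Z$ and $\Theta_{p,x_0}$ commute, and Lemma \ref{fin} gives
$$\Theta_Z\rho_p(\gamma)\Theta_Z=\Theta_Z\rho_p(\gamma)\Theta_Z\Theta_{p,x_0}+O(p^{-1/4})$$
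in operator norm. Taking the tensor product over $p$ and using \eqref{Zfix}, we get
$$\langle\rho(\gamma)\bp(h_2),\bp(h_1)\rangle\ll q^\eps\sum_{q'\mid q_\gamma}(q'/q_\gamma)^{1/4}\,\|\Theta_{q',x_0}\bp(h_2)\|\,\|\bp(h_1)\| .$$
We have $x_0\in Y_R^*(h_2)$ with $R\lee(AL)^{O(1)}$, and $R\le q$ since $X$, $A$, $L$ are small powers of $q$. By Lemma \ref{mass}, the integral of $\|\Theta_{q',x_0}\bp(h_2)\|^2$ over our domain is $\lee(AL)^{O(1)}/q'$. If $x=0$ and $y\ne0$, then $\gamma=\diag(\alpha,s)\bar u(y/s)$, and we argue in the same way with rows. So the remaining terms are $\lee(AL)^{O(1)}q^{-1/4}$ in total.

Combining this with \eqref{dg} and Lemma \ref{cusp}, we obtain
$$I(\mu)\lee A^{-1/2}+L^{-1/(n^2+1)}+L^{C}A^{-N/4}+(AL)^{C}q^{-1/8},\qquad C=C(n).$$
Choose $A=L^{C+1}$, and then take $L$ to be a sufficiently small power of $q$, depending only on $n$.
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}\label{S7}

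It is enough to prove Theorem \ref{T2}. Put $\mathcal Q=q^{d(n-1)}$, so that $q^\nu=\mathcal Q^{km/2}$, and let
$$\Lambda(z)=\mathcal Q^{z/2-1/4}L^{S_0}(1/2+z,\sigma\times\pi).$$
This function is entire because $d\ne n$. The convexity bound says that
\begin{equation}\label{conv}
\Lambda(z)\ll q^\eps(1+|z|)^{O(1)}\qquad(|\Re z|\le1/2).
\end{equation}
By Cauchy's formula, the same bound holds for $\Lambda'$ on $i\R$. The Euler factors at $S_0$ are bounded at $1/2$, so we need a power saving for $\Lambda(0)$.

We first evaluate the period. Insert $|\det h|^z$ in $I(\mu)$ and unfold by \eqref{Four}. For $\Re z$ large we may take the integral over $\lambda$ outside, and the inner integral becomes an Euler product. Its factors are given by Lemma \ref{zeta} at $p\mid q$, and by the unramified computation outside $S$. At $S_0\cup\{\infty\}$ they are entire, with value $B_v(\lambda)$ at $z=0$. Translation by $z_0$ contributes $\prod_i\mathcal Q^{m\lambda_i/2}$ and a constant of modulus one. The decay in Lemma \ref{aux} lets us continue to $z=0$, and we obtain
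\begin{equation}\label{per}
|I(\mu)|=\Big|\int_{i\R^k}\chi(\lambda)\prod_{i\le k}\prod_{j\le m}\Lambda(\lambda_i+\mu_j)\,\Omega(\lambda)\,d\lambda\Big|,\qquad\Omega(\lambda)=\frac{q^\nu B(\lambda)}{|\ell(\lambda)|^{2}}\ge0 .
\end{equation}
By Lemmas \ref{low}, \ref{Hvec}, \ref{aux} and \eqref{up}, we have $\Omega(\lambda)\ll_j q^\eps(1+|\lambda|)^{-j}$ for all $j$, and
$$\Omega(\lambda)\gg q^{-\eps}\prod_{i<j}|\lambda_i-\lambda_j|^2\qquad(|\lambda|\le1).$$

We now choose $\chi$ so that the integrand is essentially positive. On $i\R$ write $e^{z^2}\Lambda(z)=\int_\R g(u)e^{uz}du$. Shifting the contour in the inversion formula and using \eqref{conv}, we find $g(u)\ll q^\eps e^{-|u|/2}$. Cutting $g$ off smoothly at $|u|=\log X$ gives a function $\Lambda_X$ with
$$\Lambda_X(z)=e^{z^2}\Lambda(z)+O(q^\eps X^{-1/2})\qquad(z\in i\R).$$
The function $\chi(\lambda)=\prod_i\overline{\Lambda_X(\lambda_i)}^{\,m}$ satisfies the conditions of Section \ref{S3}. For $|\mu_j|\le1/X$, formula \eqref{per} becomes
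$$|I(\mu)|=\int_{i\R^k}\prod_{i\le k}e^{-m|\lambda_i|^2}|\Lambda(\lambda_i)|^{2m}\,\Omega(\lambda)\,d\lambda+O(q^\eps X^{-1/2}).$$

Put $\delta_1=1/(8k(m+k))$, and suppose that $|\Lambda(0)|\ge X^{-\delta_1}$. Then $|\Lambda(z)|\gg X^{-\delta_1}$ for $z\in i\R$ with $|z|\le X^{-2\delta_1}$. Restricting the integral to this range of the $\lambda_i$ shows that it is
$$\gg q^{-\eps}X^{-2\delta_1(mk+k^2)}=q^{-\eps}X^{-1/4}.$$
Proposition \ref{main} now gives $X^{-1/3}\ll X^{O(1)}q^{-\delta_0}$, with exponents depending only on $n$. If $\eta$ is small enough in terms of $n$, this fails for large $q$. Hence $|\Lambda(0)|<X^{-\delta_1}$, and
$$L(1/2,\sigma\times\pi)\ll q^{d(n-1)/4-\eta\delta_1}.$$
For given $n$ there are only finitely many pairs $(k,d)$. This proves Theorem \ref{T2}, and with it Theorem \ref{T1}. \qed

\end{document}
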